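\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\bS}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\be}{\mathbf e}
\newcommand{\bg}{\mathbf g}
\newcommand{\bt}{\mathbf t}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Mb}{\overline M}
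\newcommand{\br}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Modularity of Gromov--Witten theory relative to a K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a smooth projective threefold $X$ and a smooth anticanonical K3 surface $D$ on which $H^2(X)$ spans a lattice $\Lambda$ of rank at most $16$, we prove that the genus zero relative Gromov--Witten theory of $(X,D)$ is modular. Every modular function for $U\oplus\Lambda$, evaluated on the relative mirror map, is algebraic over the ring of theta functions. This holds with any number of contact points, and $D$ need not be nef or move in $X$. For smooth log Calabi--Yau pairs of any dimension, we also give a closed formula for invariants with arbitrarily many contact points in terms of those with one or two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

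\subsection{Relative invariants of log Calabi--Yau pairs}

A smooth log Calabi--Yau pair $(X,D)$ consists of a smooth complex projective variety $X$ and a smooth connected anticanonical divisor $D$. Such pairs are the pieces of Tyurin degenerations of Calabi--Yau manifolds. The degeneration formula \cite{Li} then calls for their relative invariants with all contact orders, and $D$ is usually not nef on both pieces.

In genus zero, the following tools are available.
\begin{enumerate}
\item For $D$ nef, invariants with a single contact point are local invariants \cite{vGGR}. They can be computed by a mirror theorem \cite{FTY}.
\item Invariants with two contact points are the coefficients of theta functions, the first of which is the proper Landau--Ginzburg potential \cite{GRZ,Wa,Yo1}. See \cite{Yo2} for work beyond the nef case.
\item For $D$ nef, Wang and You \cite{WY1} convert invariants with any number of contact points into invariants of toric bundles over $X$. The rank of the bundle grows exponentially with the number of contact points. Without nefness, they can trade one contact point for an interior marking on a projective bundle \cite{WY2}.
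\end{enumerate}
These results compare one Gromov--Witten theory with another. For an arbitrary pair, they leave open what kind of functions the invariants form.

\subsection{Modularity of the mirror}

For threefolds, mirror symmetry predicts an answer. The mirror of $(X,D)$ should be a fibration over the affine line, with the proper potential as coordinate, whose fibers are K3 surfaces mirror to $D$ \cite{Do,DHT}. The relative invariants should be the expansion at infinity of its period map, which takes values in an orthogonal Shimura variety.

For Fano threefolds, modularity was observed by Lian and Yau \cite{LY} and established in Picard rank one by Golyshev \cite{Go}. Its Landau--Ginzburg counterpart in all ranks is proved in \cite{DHKOP}. These arguments go through the list of Fano threefolds and use explicit equations. There is no such list for log Calabi--Yau pairs.

\begin{question}\label{q1}
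Are the relative invariants of an arbitrary pair $(X,D)$ with $D$ a K3 surface modular, and for what reason?
\end{question}

\begin{question}\label{q2}
How are the invariants with many contact points related to the mirror fibration?
\end{question}

The idea behind our answer to Question \ref{q1} is to let the pair vary in moduli. On a Noether--Lefschetz divisor the surface $D$ acquires new rational curves, and relative stable maps attach to them to form combs. We show that a certain weighted sum of these combs vanishes in the cohomology of the moduli space. The result is a linear relation among Noether--Lefschetz divisors whose coefficients are relative invariants. Such relations are controlled by modular forms. To keep this information when the singular pairs are removed from the moduli space, we take coefficients in a local system of large rank.

\subsection{Main theorems}

Let $(X,D)$ be a smooth log Calabi--Yau pair of dimension $n\ge2$, with inclusion $\iota:D\to X$. Write $[\delta]_k$ for a class $\delta\in H^*(D)$ inserted at a marking of contact order $k\neq0$, and $[\gamma]_0$ or simply $\gamma$ for an interior insertion. Let $t_1,t_2,\ldots$ be formal variables in $H^2(X,\C)$. Put $t=\sum_k[\iota^*t_k]_k$ and
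\[
\br{A_1,\ldots,A_l}=\sum_{\beta,j}\frac{Q^\beta}{j!}\langle A_1,\ldots,A_l,t,\ldots,t\rangle^{(X,D)}_{0,l+j,\beta}.
\]

Fix an ample class $H_0$. We use complex series in monomials $Q^\beta t^Ix^j$, where $j\in\Z$ and $\beta\in H_2(X,\Q)$ is zero or satisfies $H_0\cdot\beta>0$. Let $\cL$ be the ring of such series having, for each $I$, finitely many terms with $H_0\cdot\beta$ below any given bound. Let $\cO\subset\cL$ consist of the series without $x$. For $u\in\cL$, let $\cO\langle u\rangle$ be the completion of $\cO[u]$ with respect to $Q$ and $t$. We write $f'=x\,\partial f/\partial x$, and $[x^j]f$ for a coefficient.

The theta functions are $\vartheta_0=1$ and
\[
\vartheta_k=x^{-k}+\sum_{r\ge1}r\br{[1]_k,[\pt]_r}x^r .
\]
The proper potential is $W=\vartheta_1$, and $R=\cO\langle W\rangle$ is the ring of functions on the mirror affine line. The invariants with any number of contact points are collected in
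\[
v=\sum_{k\ge1}\iota^*t_k\,x^{-k}+\sum_{r\ge1}\sum_i r\br{[\delta_i]_r}\,\delta^i x^r\ \in H^2(D)\otimes\cL ,
\]
where $\delta_i,\delta^i$ are dual bases. At $t=0$ this is the series of maximal contact invariants. By Lemma \ref{lem-ambient}, $v$ has a canonical lift $\tilde v\in H^2(X)\otimes\cL$. The \emph{relative mirror map} is
\[
z^\beta=Q^\beta x^{D\cdot\beta}\exp(\beta\cdot\tilde v).
\]

Now let $n=3$ and let $D$ be a K3 surface. Let $\Lambda\subset H^2(D,\Z)$ be the saturation of the image of $H^2(X,\Z)$, and let $\rho$ be its rank. We regard $\Lambda^\vee$ as a subgroup of $H_2(X,\Q)$. A \emph{modular form} will mean a holomorphic modular form for the discriminant kernel in $SO^+(U\oplus\Lambda)$, where $U$ is the hyperbolic plane. It has a Fourier expansion $G(z)=\sum c(\lambda)z^\lambda$ over the vectors $\lambda\in\Lambda^\vee$ in the closed positive cone. It can therefore be evaluated on the relative mirror map.

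\begin{theorem}\label{thm-main}
Let $X$ be a smooth projective threefold with a smooth anticanonical K3 surface $D$, and suppose $\rho\le16$. There are algebraically independent modular forms $G_0,\ldots,G_\rho$, of even weights $w_0,\ldots,w_\rho$, such that
\begin{equation}\label{eq-main}
G_i(z)\,(W')^{w_i}\in R=\cO\langle W\rangle .
\end{equation}
For every modular form $G$ of weight $w$, the series $G(z)(W')^w$ is algebraic over the fraction field of $R$. In particular, so is the value of every modular function.
\end{theorem}

\begin{remark}
For an elliptic fibration over the affine line, the analogue of \eqref{eq-main} says that the Weierstrass coefficients $g_2,g_3$ are polynomials in the coordinate on the base. The Shimura variety of $U\oplus\Lambda$ has dimension $\rho$. It is the period space of the Dolgachev--Nikulin mirrors of $D$ whenever these exist. So Theorem \ref{thm-main} says that the relative mirror map, which is defined only near $W=\infty$, extends over a finite cover of the mirror affine line.
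\end{remark}

At $t=0$, the series $xW$ and $\tilde v$ involve only the monomials $Q^\beta x^{D\cdot\beta}$. We can therefore define series $\omega$ and $\mu$ in new variables $y$ by
\begin{equation}\label{eq-initial}
y^\beta=Q^\beta W^{-D\cdot\beta},\qquad \omega(y)=-W/W',\qquad \mu(y)=\tilde v+D\log(xW)\qquad(t=0).
\end{equation}
Then $z^\beta=y^\beta\exp(\beta\cdot\mu(y))$, and \eqref{eq-main} becomes a vanishing theorem.

\begin{corollary}\label{cor-vanish}
In the situation of Theorem \ref{thm-main}, at $t=0$ we have
\[
G_i(z)=\omega(y)^{w_i}\sum_{D\cdot\beta\le w_i}c_{i,\beta}\,y^\beta,\qquad c_{i,\beta}\in\C .
\]
\end{corollary}

\subsection{A closed formula for all contact orders}

Our answer to Question \ref{q2} holds in every dimension. Adding contact points amounts to composing the two series \eqref{eq-initial} with a polynomial.

Let $s(u)=\sum_{k\ge0}s_ku^k$, with formal variables $s_k\in H^2(X,\C)$. Put
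\begin{equation}\label{eq-disc}
\begin{gathered}
y(u)^\beta=Q^\beta u^{-D\cdot\beta}\exp(\beta\cdot s(u)),\qquad \omega(y(u))=\sum_j\omega_ju^j,\\
\log(xu)=-\sum_{j\ne0}\frac{\omega_j}{j\,\omega_0}u^j .
\end{gathered}
\end{equation}
The last equation determines $u$ as a series in $x$.

\begin{theorem}\label{thm-closed}
Let $(X,D)$ be any smooth log Calabi--Yau pair of dimension $n\ge2$. There are unique series $s_k\in H^2(X)\otimes\cO$, vanishing at $t=0$, for which
\begin{equation}\label{eq-closed}
\tilde v=s(u)+\mu(y(u))-D\log(xu)
\end{equation}
holds modulo positive powers of $x$. For these series, \eqref{eq-closed} holds exactly, and $R=\cO\langle u\rangle$.
\end{theorem}

The non-positive part of $\tilde v$ is $\sum t_kx^{-k}$, and the positive part consists of the invariants. So the maximal contact invariants and the proper potential determine every invariant
\[
\langle[\delta]_r,[\iota^*H_1]_{k_1},\ldots,[\iota^*H_j]_{k_j}\rangle^{(X,D)}_{0,j+1,\beta},\qquad \delta\in H^*(D),\quad H_i\in H^2(X).
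\]
Here the maximal contact invariants are those with one interior marking, as in \eqref{eq-lift}. The formula is the same for all pairs, and no invariants of $D$ enter it.

\subsection{Future directions}

Theorem \ref{thm-main} stops short of the full prediction in two respects.
\begin{itemize}
\item We do not prove that the finite cover is trivial. Does \eqref{eq-main} hold for every modular form of even weight? The forms we construct have large weight.
\item The ranks $17\le\rho\le20$ are not covered. For $\rho\ge19$ the K3 surface has at most one modulus, and the method gives no information.
\end{itemize}

\section{The comb formula}\label{sec-comb}

We use the genus zero relative theory of Fan, Wu and You \cite{FWY}, which allows negative contact orders. Its pairing matches $[\delta]_k$ with $[\delta']_{-k}$ by the Poincar\'e pairing of $D$, or of $X$ if $k=0$. It satisfies the WDVV equation \cite[Proposition 7.5]{FWY}. For a log Calabi--Yau pair, the virtual dimension is $n-3$ plus the number of markings of non-negative contact order. Degrees of cohomology classes are real degrees.

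For the moment let $(X,D)$ be any smooth projective pair, and replace $t$ by a general formal insertion $\bt=[\gamma]_0+\sum_{k\ge1}[\tau_k]_k$. Define
\[
V=\iota^*\gamma+\sum_k\tau_kx^{-k}+\sum_{r\ge1}\sum_{\beta,j}\frac{r\,x^rQ^\beta}{j!}\,\ev_{0*}\Big(\prod_{i=1}^j\ev_i^*\bt\cap[\Mb_\beta(X,D)]^{\vir}\Big),
\]
where the marking $p_0$ has contact order $r$ and $\ev_0$ maps to $D$. We use the convention $[\delta]_{-0}=[\iota_*\delta]_0$.

\begin{proposition}\label{prop-comb}
For $r\ge0$ and $\delta\in H^*(D)$,
\begin{equation}\label{eq-comb}
\br{[\delta]_{-r}}=[x^{-r}]\Big(\frac12\int_D\delta V^2+\sum_{\alpha\ne0}\sum_j\frac{Q^{\iota_*\alpha}x^{D\cdot\alpha}}{j!}\langle\delta,V,\ldots,V\rangle^D_{0,j+1,\alpha}\Big).
\end{equation}
This comes from an identity of cycles on the space of stable maps to $X$ for which $p_0$ and the relative markings map to $D$.
\end{proposition}

The case $r=0$ is a version of Gathmann's recursion \cite{Ga} and of the Hamilton--Jacobi equation of symplectic field theory \cite{EGH}.

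\begin{proof}
The right side is a sum over combs. The handle is a stable map to $D$ of class $\alpha$ carrying $p_0$. Each tooth is a relative stable map, attached at a marking of contact order $k_e$ and weighted by $k_e$. The coefficient of $x^{-r}$ imposes
\[
D\cdot\alpha+\sum_e k_e=\sum_i k_i-r,
\]
where $i$ runs over the positive markings on the handle. A constant handle contributes to primary invariants only if it has three special points.

In genus zero, the virtual class of rubber maps pushes forward to that of $\Mb_{0,j+1}(D,\alpha)$ \cite{JPPZ}. Hence for $r>0$ the sum over combs is the formula of \cite[Example 5.5]{FWY}; see also \cite[Section 2.2]{FW}.

For $r=0$, degenerate $X$ to $X\cup_DP$, where $P$ is the projective completion of the normal bundle of $D$. The divisor $D$ specializes to a section $D_\infty\subset P$ disjoint from the gluing section $D_0$. Apply the degeneration formula \cite{Li,AF}, and intersect with the strict transform of $D\times\mathbb A^1$ at the interior marking $p_0$. This places $p_0$ on a vertex over $(P,D_0+D_\infty)$. By rigidification \cite[Lemma 2]{MP1} and the preceding paragraph, that vertex pushes forward to $[\Mb_{0,j+1}(D,\alpha)]^{\vir}$. Any other vertex over $P$ pushes forward to zero unless it is a fiber cover with exactly two markings; see \cite[Section 5]{vGGR} and \cite[Lemma 3.4]{WY1}. Such a cover of degree $k$ contributes $1/k$, which cancels the weight of its edge. The graph is a tree, so what remains is a comb.
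\end{proof}

We return to a log Calabi--Yau pair. The sum over $\alpha$ in \eqref{eq-comb} vanishes for $\delta=1$ by the fundamental class axiom. It also vanishes for $\deg\delta\ge2n-4$, because $\Mb_{0,1}(D,\alpha)$ has virtual dimension $n-3$.

Further insertions are obtained by differentiating \eqref{eq-comb} in $\bt$. We write $V_{A_1,\ldots,A_l}$ for the derivatives of $V$ at $\bt=t$. They have degree $2+\sum(\deg A_i-2)$. In particular $V=v$ and $V_{[1]_k}=\vartheta_k$.

The next lemma is known at $t=0$; see \cite{Wa,Yo1}.

\begin{lemma}\label{lem-ring}
The $\vartheta_k$, $k\ge0$, form a topological basis of $R$ over $\cO$. A series $f\in\cL$ lies in $R$ if and only if $[x^0](f\vartheta_k')=0$ for all $k\ge1$.
\end{lemma}

\begin{proof}
By dimension, $\br{[1]_a,[1]_b,A}$ can be nonzero only for $A=[\pt]_{-r}$ with $r\ge0$. By \eqref{eq-comb} it then equals
\[
c_{ab}^r:=[x^{-r}](\vartheta_a\vartheta_b).
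\]
The series $f_{ab}=\vartheta_a\vartheta_b-\sum_{r\ge0}c^r_{ab}\vartheta_r$ has only positive powers of $x$. The WDVV equation for $[1]_a,[1]_b,[1]_c,[\pt]_{-l}$ says that $\sum_rc^r_{ab}[x^{-l}](\vartheta_r\vartheta_c)$ is symmetric in $a,b,c$. Hence
\[
[x^{-l}](f_{ab}\vartheta_c)=[x^{c-l}]f_{ab}
\]
is symmetric too. Taking $l=a$ and $c=a+j$ gives $[x^j]f_{ab}=[x^0]f_{cb}=0$. So the $\vartheta_k$ span a ring. This ring is $R$, since $W^k=\vartheta_k$ at $Q=0$.

If $f\in R$, then $f\vartheta_k'$ is the derivative of an element of $R$ and has no constant term. For the converse, subtract an element of $R$ so that $f$ has only positive powers. Then $[x^0](f\vartheta_k')=-k[x^k]f$.
\end{proof}

Define $\tilde v\in H^2(X)\otimes\cL$ to be the unique series with non-positive part $\sum_{k\ge1}t_kx^{-k}$ such that
\begin{equation}\label{eq-lift}
[x^0]\big((\gamma\cdot\tilde v)\,\vartheta_j\big)=\br{\gamma,[1]_j}\qquad\text{for all }\gamma\in H^{2n-2}(X),\ j\ge1 .
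\end{equation}

\begin{lemma}\label{lem-ambient}
We have $\iota^*\tilde v=v$. If $\delta\in H^{2n-4}(D)$ satisfies $\iota_*\delta=0$, then for all $\delta'\in H^2(D)$,
\[
\delta\cdot V_{[\delta']_k}=-(\delta\cdot\delta')\,\vartheta_k'/k .
\]
\end{lemma}

\begin{proof}
A series $f$ is determined by its non-positive part and the coefficients $[x^0](f\vartheta_j)$, $j\geq1$. For any $\delta\in H^{2n-4}(D)$, formula \eqref{eq-comb} gives $\br{\iota_*\delta,[1]_j}=[x^0]((\delta\cdot v)\vartheta_j)$. This proves the first claim.

If $\iota_*\delta=0$, then $\delta\cdot v=0$. Differentiating once more gives $[x^0]((\delta\cdot V_{[\delta']_k})\vartheta_j)=0$. The series $-(\delta\cdot\delta')\vartheta_k'/k$ has the same property and the same non-positive part.
\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

In this section $D$ is a K3 surface and $\rho\le16$. The proof has four parts.
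\begin{itemize}
\item We put $(X,D)$ in a family that dominates the period space of $D$.
\item We apply the comb formula to this family and obtain relations among Heegner divisors with coefficients.
\item We construct functionals on these divisors, with prescribed values, from compact Shimura curves.
\item Each functional turns the relations into \eqref{eq-main} for a theta lift $G$. Leading Fourier coefficients show that there are enough such lifts.
\end{itemize}

\subsection{A family of pairs}

We first note that $H^1(\cO_X)=H^2(\cO_X)=0$. The sequence $0\to K_X\to\cO_X\to\cO_D\to0$ and Serre duality show that the two groups have the same dimension. Since $K_X=-D$, the variety $X$ is covered by rational curves that meet $D$. The Albanese map contracts both these curves and $D$, so it is constant.

Thus $\Lambda$ has signature $(1,\rho-1)$, and $T=\Lambda^\perp\subset H^2(D,\Z)$ has signature $(2,20-\rho)$. Rationally, $T$ is the kernel of $\iota_*$. We identify $\Lambda^\vee/\Lambda$ with $T^\vee/T$ by means of $H^2(D,\Z)$. Let $\DD$ be the component of the period domain of $T$ that contains the period of $D$.

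\begin{lemma}\label{lem-family}
There exist
\begin{itemize}
\item a neat arithmetic group $\Gamma\subset O(T)$ preserving $\DD$ and acting trivially on $T^\vee/T$;
\item a dense Zariski open subset $Y^\circ$ of $Y=\Gamma\backslash\DD$, and a connected finite \'etale cover $B\to Y^\circ$;
\item a smooth projective family $(\cX,\cD)\to B$ of pairs deformation equivalent to $(X,D)$, with period map $B\to Y$, in which $H^2(X)$ is constant and $H_0$ is ample.
\end{itemize}
\end{lemma}

\begin{proof}
This follows Beauville's argument for Fano threefolds \cite{Be}. Deformations of $(X,D)$ are unobstructed \cite{Ia,Sa}. The sequence
\[
0\to T_X(-D)\to T_X(-\log D)\to T_D\to0
\]
is isomorphic to the residue sequence of $\Omega^2_X(\log D)$. So the image of $H^1(T_X(-\log D))$ in $H^1(T_D)\cong H^{1,1}(D)$ is the kernel of $\iota_*$. Hence the local period map to $\DD$ is a submersion.

Since $H^2(\cO_X)=0$, an embedding by a high multiple of $H_0$ extends to all small deformations. The Hilbert scheme of pairs thus provides an algebraic family containing them. After a finite \'etale cover, the monodromy is trivial on $H^2(X)$ and lies in a neat group $\Gamma$. The period map to $Y$ is dominant, and it is algebraic by Borel's theorem. Restrict to a subvariety that is generically finite over $Y$, and shrink it.
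\end{proof}

Write $\pi:\cD\to B$ for the projection. The monodromy group on $T$ has finite index in $\Gamma$, so it is Zariski dense in $SO(T)$.

\subsection{Heegner divisors with coefficients}

Let
\[
\cA=\bigoplus_{m\ge0}\bS_m
\]
be the quotient of $\operatorname{Sym}(T_\C)$ by the ideal generated by the invariant quadratic tensor. Each $\bS_m$ is an irreducible representation of $SO(T)$. It defines a local system on $Y$ and on $B$.

For $a\in T^\vee$ with $a^2<0$, let $\DD_a=a^\perp\subset\DD$. Its image in $Y$ is a Heegner divisor. As in \cite{FM}, it carries the class
\[
Z_m(a)=\sum_{b\in\Gamma a}[\DD_b]\otimes b^m\in H^2(Y,\bS_m).
\]
For $d\in\Q_{>0}$ and $\epsilon\in T^\vee/T$, let $Z_m(d,\epsilon)$ be the sum of $Z_m(a)$ over the finitely many $\Gamma$-orbits of vectors $a\in\epsilon$ with $a^2=-2d$.

\begin{lemma}\label{lem-kernel}
For $m>0$, the kernel of $H^2(Y,\bS_m)\to H^2(Y^\circ,\bS_m)$ is spanned by the classes $Z_m(a)$ of the Heegner divisors contained in $Y\setminus Y^\circ$.
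\end{lemma}

\begin{proof}
The kernel is the image of $\bigoplus H^0(Z^{\mathrm{sm}},\bS_m)$, where $Z$ runs over the divisorial components of $Y\setminus Y^\circ$. Let $T_Z\subset T_\Q$ be the transcendental part at a very general point of $Z$.

By Zarhin \cite{Za}, the Hodge group of $T_Z$ is an orthogonal or unitary group over its endomorphism field. If that field is not $\Q$, the corresponding period domain has dimension at most $\frac12(22-\rho)-1$. This is less than $\dim Z=19-\rho$. So the Hodge group is $SO(T_Z)$, and $\dim T_Z\ge21-\rho\ge5$.

The monodromy on $Z^{\mathrm{sm}}$ is infinite, and the identity component of its Zariski closure is normal in the Hodge group \cite{An}. That component is therefore $SO(T_Z)$. If $T_Z=T_\Q$, there are no invariants in $\bS_m$. Otherwise $T_Z=a^\perp$ and $Z$ is the Heegner divisor of $a$. The invariants are then spanned by $a^m$.
\end{proof}

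Write $1/\Delta(q)=q^{-1}\prod_{i\geq1}(1-q^i)^{-24}=\sum_{j\ge-1}p(j)q^j$, with $p(j)=0$ for all other $j$. For $\lambda\in\Lambda^\vee$ with $H_0\cdot\lambda>0$, put
\begin{equation}\label{eq-N}
N_m(\lambda)=\sum_{k\ge1,\ \lambda/k\in\Lambda^\vee}k^{m-3}\sum_{d>0}p\Big(\frac{\lambda^2}{2k^2}-d\Big)Z_m(d,\lambda/k).
\end{equation}

Let $M_\lambda$ be the space of unpointed genus zero stable maps to fibers of $\pi$ whose class has the form $\alpha=\lambda+a$ with $a\in T^\vee$. Then $a$ is a flat section of $T^\vee$ over $M_\lambda$.

\begin{lemma}\label{lem-NL}
For $m>0$, the pushforward of $a^m\cap[M_\lambda]^{\vir}$ to $B$ is Poincar\'e dual to the pullback of $N_m(\lambda)$.
\end{lemma}

\begin{proof}
The virtual dimension is $\dim B-1$, and the components with $a=0$ contribute nothing. Locally on $B$, the part with a given $a\ne0$ lies over the smooth divisor $\DD_a$. So it pushes forward to a multiple of $[\DD_a]$.

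The multiplicity can be computed on a transverse disc. By the local form of the Gromov--Witten/Noether--Lefschetz correspondence \cite[proof of Theorem 1]{MP2}, it is the reduced genus zero invariant of a K3 surface in class $\alpha$. By the Yau--Zaslow formula for all classes \cite[Theorem 1]{KMPS}, this invariant is $\sum_{k\mid\alpha}k^{-3}p(\alpha^2/2k^2)$. The latter expression vanishes when $\alpha$ is not effective. Summing over $a$ and using $Z_m(ka)=k^mZ_m(a)$ gives \eqref{eq-N}.
\end{proof}

\subsection{The relation}

\begin{proposition}\label{prop-relation}
For all sufficiently large $m$ and all $k_1,\ldots,k_{m-1}\ge1$,
\begin{equation}\label{eq-relation}
\sum_{\lambda}N_m(\lambda)\,[x^0]\big(z^\lambda\,\vartheta'_{k_1}\cdots\vartheta'_{k_{m-1}}\big)=0
\end{equation}
in $H^2(Y^\circ,\bS_m)$, coefficient by coefficient in $Q$ and $t$.
\end{proposition}

\begin{proof}
It is enough to prove this after pullback to $B$. Compactify $(\cX,\cD)$ to a smooth projective pair over a compactification of $B$. Restrict the cycle identity of Proposition \ref{prop-comb} to the open substack of maps to fibers over $B$. In genus zero, the virtual classes there are those of the family. So \eqref{eq-comb} holds with $\int_D$ replaced by $\pi_*$ and with brackets taking values in the cohomology of $B$.

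As this is an identity of cycles proper over $B$, the insertions may have coefficients in local systems on $B$. Coefficients in $\cA$ will be multiplied in $\cA$. We use throughout that the Leray spectral sequences of $\cX$ and $\cD$ over $B$ degenerate.

Choose $\be\in H^2(\cD,\bS_1)$ restricting on each fiber to the identity of $T$, viewed as an element of $T_\C\otimes T_\C$. Extend the classes of $H^2(X)$ to $\cX$. With new variables $\nu_k$, form all brackets in this proof at
\[
\bt=\sum_k[\iota^*t_k+\nu_k\be]_k .
\]
Then $\br{A_1,\ldots,A_l}$ has degree $\sum(\deg A_i-2)$ on $B$. The terms of degree $j$ in the $\nu_k$ carry a coefficient in $\bS_j$. We compute both sides of \eqref{eq-comb} for $r=0$ and $\delta=\be$.

\smallskip\noindent\emph{Step 1: the series $V$.}
Since $R^1\pi_*\C=0$ and the $\bS_j$ are irreducible and pairwise distinct,
\[
H^2(\cD,\cA)=\Lambda_\C\oplus\C\be\oplus\pi^*H^2(B,\cA).
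\]
The first two components of $V$ can be read off on a fiber. By Lemma \ref{lem-ambient},
\[
V=v+\nu\,\be+\pi^*\kappa,\qquad \nu=-\sum_k\nu_k\vartheta'_k/k ,
\]
for some series $\kappa$ with values in $H^2(B,\cA)$. Moreover,
\begin{equation}\label{eq-null}
\pi_*(\be\,c)=0\qquad\text{for every }c\in H^2(\cD,\cA),
\end{equation}
because this class lies in $\bigoplus_{j>0}H^0(B,\bS_j)=0$.

\smallskip\noindent\emph{Step 2: the right side.}
By \eqref{eq-null}, $\pi_*(\be V^2)=\pi_*(\be(v+\nu\be)^2)$. This has degree at most two in the $\nu_k$.

On a curve of class $\lambda+a$, the classes $\be$ and $V$ have integrals $a$ and $\lambda\cdot v+\nu a$. By the divisor equation and Lemma \ref{lem-NL}, the sum over $\alpha$ in \eqref{eq-comb} contributes
\begin{equation}\label{eq-rhs}
[x^0]\sum_\lambda\sum_{m\ge1}z^\lambda\frac{\nu^{m-1}}{(m-1)!}N_m(\lambda).
\end{equation}

\smallskip\noindent\emph{Step 3: the left side.}
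We claim that $\br{\iota_*\be}$ has bounded degree in the $\nu_k$. Let $\cH$ be the local system with fiber $H^3(X,\C)$, and let $\bg\in H^3(\cX,\cH^\vee)$ lift its identity. The class $\iota_*\be$ vanishes on the fibers, and $H^1(X)=0$. Hence
\[
\iota_*\be=\xi\,\bg+\sum_i\xi_iH_i+\xi_\infty ,
\]
where the $H_i$ form a basis of $H^2(X)$, and
\[
\xi\in H^1(B,\cH\otimes\bS_1),\qquad \xi_i\in H^2(B,\bS_1),\qquad \xi_\infty\in H^4(B,\bS_1).
\]
Brackets of negative degree vanish, so
\begin{equation}\label{eq-two}
\br{\iota_*\be}=\xi\br{\bg}+\sum_i\xi_i\br{H_i},\qquad
\br{\iota_*\be,\bg,[1]_k}=\xi\br{\bg,\bg,[1]_k}.
\end{equation}
The bracket $\br{H_i}$ lies in $H^0(B,\cA)=\bS_0$, so it does not involve the $\nu_k$.

To bound $\br{\bg}$, differentiate \eqref{eq-comb} along $\bg$ and $[1]_k$. The terms with $\alpha\ne0$ vanish, since integrating over the markings leaves a class of degree $-1$ on $M_\lambda$. We obtain
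\[
\br{\iota_*\be,\bg,[1]_k}=[x^0]\,\pi_*\big(\be\,V_{\bg}\,\vartheta_k+\be\,V\,V_{\bg,[1]_k}\big).
\]
Here $V_{[1]_k}=\vartheta_k$ because $H^0(\cD,\cA)=\C$. The class $V_{\bg,[1]_k}$ has degree one, so it is pulled back from $B$. The second term therefore vanishes by \eqref{eq-null}. Since $V_\bg$ has no negative powers of $x$, the first term is $k\br{[\be]_k,\bg}$. Together with \eqref{eq-two}, this gives
\[
k\,\frac{\partial}{\partial\nu_k}\br{\bg}=\xi\br{\bg,\bg,[1]_k}.
\]
The part of $\br{\bg,\bg,[1]_k}$ of degree $j$ in the $\nu$ variables lies in $H^0(B,\cH^\vee\otimes\cH^\vee\otimes\bS_j)$. This group is zero as soon as $\dim\bS_j>b_3(X)^2$. The claim follows.

\smallskip
By the three steps, \eqref{eq-rhs} has bounded degree in the $\nu_k$. Its coefficient of $\nu_{k_1}\cdots\nu_{k_{m-1}}$ is a nonzero multiple of the left side of \eqref{eq-relation}.
\end{proof}

\subsection{Test curves}

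From now on $m$ is even and positive. Let $P\subset T_\Q$ be an anisotropic subspace of signature $(2,1)$. Its complement $K=P^\perp$ is negative definite of dimension $19-\rho\ge3$. Write $b=b_P+b_K$ for $b\in T_\Q$.

Let $\DD_P\subset\DD$ be the period domain of $P$, and let $\Gamma_P\subset\Gamma$ be the subgroup acting trivially on $K$. Then $C_P=\Gamma_P\backslash\DD_P$ is a smooth compact curve mapping to $Y$. Let $e_P>0$ be the degree of the Hodge line bundle on it.

An isotropic vector $\eta\in K_\C$ defines a morphism of local systems $\bS_m\to\C$ on $C_P$, sending $b^m$ to $(b\cdot\eta)^m$. Integration over $C_P$ then gives a functional $\varphi_{P,\eta}$ on $H^2(Y,\bS_m)$. We call any linear combination of such functionals, for varying $P$ and $\eta$, a \emph{test functional}.

If $b_P^2<0$, then $\DD_b$ meets $\DD_P$ transversely in one point. If $b_P=0$, then $\DD_b$ contains $\DD_P$, and its normal bundle is dual to the Hodge bundle. In all other cases they are disjoint. Hence
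\begin{equation}\label{eq-pairing}
\varphi_{P,\eta}(Z_m(a))=\sum_{b\in\Gamma_P\backslash\Gamma a,\ b_P^2<0}(b_K\cdot\eta)^m-e_P\sum_{b\in\Gamma a\cap K}(b\cdot\eta)^m .
\end{equation}
Both sums are finite, and their index sets do not depend on $m$ or $\eta$.

\begin{lemma}\label{lem-indep}
Let $a_1,\ldots,a_l$ define distinct Heegner divisors in $Y$. For all sufficiently large even $m$, there is a test functional with any prescribed values on $Z_m(a_1),\ldots,Z_m(a_l)$.
\end{lemma}

\begin{proof}
The space $a_i^\perp$ has signature $(2,19-\rho)$ and dimension at least five. Over any $p$-adic field it therefore contains an anisotropic ternary subspace. By weak approximation on the Grassmannian, it contains a rational anisotropic subspace $P_i$ of signature $(2,1)$. Put $K_i=P_i^\perp$ and $|a|=\sqrt{-a^2}$.

Suppose that $\sum_jc_j|a_j|^{-m}Z_m(a_j)$ is killed by all $\varphi_{P_i,\eta}$. We must show that all $c_j$ vanish.

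Consider finitely many pairwise non-proportional linear forms on $K_i$. For large $m$, their $m$-th powers are linearly independent on the isotropic cone. Indeed, on a general conic they become pairwise non-proportional polynomials $f_h$ in one variable. The Wronskian of the $f_h^m$, divided by $\prod f_h^m$, is a polynomial in $m$. Its leading coefficient is the Vandermonde determinant of the logarithmic derivatives of the $f_h$, which is nonzero.

We may therefore isolate in \eqref{eq-pairing} the terms for which $b_{K_i}$ is a nonzero multiple of $a_i$. This gives, for every $i$,
\[
\sum_jc_j\Big(-e_{P_i}\delta_{ij}+\sum_b\big(|b_{K_i}|/|b|\big)^m\Big)=0 .
\]
The inner sum runs over finitely many $b\in\Gamma a_j$ with $b_{P_i}^2<0$, and each of these satisfies $|b_{K_i}|<|b|$. As $m\to\infty$, the matrix of this system tends to an invertible diagonal matrix. So $c=0$ for large $m$.
\end{proof}

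The link between rational curves on K3 surfaces and theta lifts in the next lemma goes back to Harvey and Moore \cite{HM}.

\begin{lemma}\label{lem-lift}
Let $m\ge4$, and let $\varphi$ be a test functional with $\varphi(Z_m(d,\epsilon))=0$ whenever $d\le1$. Then
\[
G_\varphi(z)=\sum_\lambda\varphi(N_m(\lambda))\,z^\lambda
\]
is a modular form of weight $m-2$.
\end{lemma}

\begin{proof}
Let $\mathfrak e_\epsilon$ be the standard basis of the group ring of $T^\vee/T$, and put
\[
\Phi=\sum_{d,\epsilon}\varphi(Z_m(d,\epsilon))\,q^d\,\mathfrak e_\epsilon .
\]
We claim that $\Phi$ is a holomorphic modular form of weight $m+11-\rho/2$ for the dual Weil representation of $T$. For this claim we may assume $\varphi=\varphi_{P,\eta}$.

Split each coset $\epsilon$ into cosets of $(P\cap T)\oplus(K\cap T)$. By \eqref{eq-pairing}, $\Phi$ is then obtained from the tensor product of two series. The first is the generating series of degrees of Heegner divisors on $C_P$, with constant term $-e_P$. It has weight $3/2$ by \cite{KM,Bo2}. The second is the theta series of $K\cap T$ with harmonic coefficient $(b\cdot\eta)^m$, of weight $m+(19-\rho)/2$. Each transforms under the dual Weil representation of its lattice. This proves the claim.

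The dual Weil representation of $T$ is the Weil representation of $U\oplus\Lambda$. By the hypothesis on $\varphi$, the form $\Phi/\Delta=\sum c(j,\epsilon)q^j\mathfrak e_\epsilon$ is a cusp form of weight $1+w-\rho/2$, where $w=m-2$. By \cite[Theorem 14.3]{Bo1}, such a cusp form has a holomorphic additive lift of weight $w$, with Fourier expansion
\[
\sum_{k\ge1}\ \sum_{\lambda^2>0,\ H_0\cdot\lambda>0}k^{w-1}c(\lambda^2/2,\lambda)\,z^{k\lambda}.
\]
By \eqref{eq-N}, this is $G_\varphi$.
\end{proof}

\subsection{Conclusion}

Let $a\in T^\vee$ be primitive, with $d=-a^2/2$ so large that its Heegner divisor is not contained in $Y\setminus Y^\circ$. Let $\epsilon$ be its coset. For every large even $m$, Lemma \ref{lem-indep} provides a test functional $\varphi$ with the following values:
\begin{itemize}
\item $1$ on $Z_m(a)$;
\item $0$ on the Heegner divisors contained in $Y\setminus Y^\circ$;
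\item $0$ on every other Heegner divisor defined by a vector $b\in T^\vee$ with $-b^2/2<4d$.
\end{itemize}
The series of Lemma \ref{lem-lift} is then
\begin{equation}\label{eq-Phi}
\Phi=q^d(\mathfrak e_\epsilon+\mathfrak e_{-\epsilon})+O(q^{4d}).
\end{equation}

By Lemma \ref{lem-kernel}, $\varphi$ kills every class that vanishes on $Y^\circ$. Apply it to \eqref{eq-relation} with $k_1=\cdots=k_{m-2}=1$. We get
\[
[x^0]\big(G_\varphi(z)(W')^{m-2}\vartheta_k'\big)=0\qquad\text{for all }k\geq1 .
\]
By Lemma \ref{lem-ring}, $G_\varphi(z)(W')^{m-2}\in R$. Since $G_\varphi$ has weight $m-2$, this is \eqref{eq-main}.

It remains to find $\rho+1$ independent forms among the $G_\varphi$. Choose $\ell\in\Lambda_{\mathbb R}$ in the positive cone, with $\ell^2=1$, lying on no rational hyperplane. The \emph{leading exponent} of a nonzero modular form is the exponent $\lambda$ in its Fourier expansion that minimizes $\ell\cdot\lambda$. It is additive under products.

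Let $\lambda(a)$ minimize $\ell\cdot\lambda$ among the vectors of the positive cone with $\lambda\in\pm\epsilon$ and $\lambda^2\ge2d-2$. Every point of $\Lambda_{\mathbb R}$ lies within a bounded distance of the coset $\epsilon$. Applying this to $(\sqrt{2d}+C)\ell$ for a large constant $C$ gives
\[
\sqrt{2d-2}\le\sqrt{\lambda(a)^2}\le\ell\cdot\lambda(a)\le\sqrt{2d}+O(1).
\]
For large $d$, all $\lambda$ with $0<\ell\cdot\lambda\le\ell\cdot\lambda(a)$ thus have $\lambda^2/2<4d-1$. By \eqref{eq-Phi} and the positivity of $p(j)$ for integers $j\ge-1$, the leading exponent of $G_\varphi$ is $\lambda(a)$. It does not depend on $m$.

The same inequalities show that $\lambda(a)/\sqrt{2d}\to\ell$ as $d\to\infty$. As $\ell$ lies on no rational hyperplane, there are $a_1,\ldots,a_\rho$ for which the $\lambda(a_i)$ form a basis of $\Lambda_\Q$. Take one form for each $a_i$, and a second form of different weight for $a_1$. The $\rho+1$ vectors (weight, leading exponent) are linearly independent. Hence these forms $G_0,\ldots,G_\rho$ are algebraically independent.

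Finally, $G\mapsto G(z)(W')^w$ is a ring homomorphism. It is injective in each weight, as one sees from the terms of lowest degree in $Q$. The ring of modular forms has transcendence degree $\rho+1$. So every $G$ satisfies a nonzero homogeneous equation over $\C[G_0,\ldots,G_\rho]$. The image of that equation is a nonzero equation for $G(z)(W')^w$ over $R$. This proves Theorem \ref{thm-main}. \qed

\section{Special cases}

\subsection{One and two contact points}

At $t=0$ we have $G_i(z)(W')^{w_i}=W^{w_i}G_i(z)/\omega^{w_i}$, and $G_i(z)/\omega^{w_i}$ is a series in $y$. Since $W^{w_i}y^\beta=Q^\beta W^{w_i-D\cdot\beta}$, membership in $R$ means that only terms with $D\cdot\beta\le w_i$ occur. This proves Corollary \ref{cor-vanish}.

If $D$ is nef, then $v$ at $t=0$ is a generating series of local invariants of $K_X$ \cite{vGGR}. Corollary \ref{cor-vanish} is then a system of equations linking these local invariants to the proper potential.

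\subsection{Fano threefolds}

If $D$ is ample, take $H_0=D$. The sums in Corollary \ref{cor-vanish} are finite. So $G(z)/\omega(y)^w$ is an algebraic function of $y$ for every modular form $G$ of weight $w$. Up to a finite cover, this explains the modularity found in \cite{LY,Go} without computing any quantum period.

For example, let $D\subset\mathbb P^3$ be a general quartic, with hyperplane class $H$. The points at which a line has fourfold contact form the flecnodal curve, of class $20H$. Two lines have threefold contact at a general point. Thus
\[
\tilde v=80H\,Qx^4+\cdots,\qquad W=x^{-1}+6Qx^3+\cdots,
\]
and therefore
\begin{equation}\label{eq-quartic}
\omega=1+24y+\cdots,\qquad \mu=104H\,y+\cdots .
\end{equation}
The classical identity $z\prod_{i\geq1}(1-z^i)^8(1-z^{2i})^8=y\,\omega^4$ has the shape given by Corollary \ref{cor-vanish}, with $w=4$.

\subsection{Pairs that are not Fano}

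Theorem \ref{thm-main} applies to the following pairs whenever $\rho\le16$:
\begin{itemize}
\item both components of any projective Tyurin degeneration of Calabi--Yau threefolds with K3 double locus;
\item smooth weak Fano threefolds with a smooth anticanonical surface, and their blow-ups along arbitrary smooth curves in that surface;
\item economic resolutions of Fano threefolds with terminal quotient singularities and a quasi-smooth anticanonical K3 surface.
\end{itemize}
In many of these cases $D$ is the only member of $|-K_X|$.

\section{Computing invariants with several contact points}

We illustrate Theorem \ref{thm-closed} with lines in $\mathbb P^3$ relative to a quartic. Identify $H^2(\mathbb P^3)$ with $\C$ and work to first order in $Q$. By \eqref{eq-disc} and \eqref{eq-quartic},
\[
\log(xu)=Qh(u),\qquad h(u)=-24\sum_{j\neq0}\frac{u^j}{j}\,[u^{j+4}]e^{s(u)} .
\]
By \eqref{eq-closed}, the positive part of $\tilde v$ is the positive part in $x$ of
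\[
Q\Big(\Big(u\frac{ds}{du}-4\Big)h(u)+104\,u^{-4}e^{s(u)}\Big),\qquad u=x^{-1},\quad s(u)=\sum_{k\geq1} t_ku^k .
\]
For $r+k_1+\cdots+k_j=4$ this gives
\[
\langle[H]_r,[H]_{k_1},\ldots,[H]_{k_j}\rangle_{0,j+1,1}=\frac4r\Big(104-\frac{96}r+24\sum_i\frac{k_i}{r+k_i}\Big).
\]
The contact profiles $(4)$, $(3,1)$, $(2,2)$, $(2,1,1)$, $(1,1,1,1)$ give
\[
80,\qquad104,\qquad136,\qquad144,\qquad176,
\]
whichever part is taken as $r$.

The last number can be checked by hand. There are $2\cdot4^4=512$ lines meeting four general plane sections of $D$. Of these, $288$ pass through exactly one point common to two of the sections, and $48$ pass through two such points. This leaves $176$.

\section{Proof of Theorem \ref{thm-closed}}

We derive from WDVV a system of equations that determines the invariants from their values at $t=0$. We then check that the right side of \eqref{eq-closed} solves it. Exchanging the coordinate $x$ for $u$ is in the spirit of the hodograph method for Whitham equations \cite{Kr}.

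For $H\in H^2(X)$, let $\partial_{H,0}$ be the derivation $Q^\beta\mapsto(H\cdot\beta)Q^\beta$. For $k\geq1$, let $\partial_{H,k}$ be the derivative with respect to $t_k$ in the direction $H$. For $f=\sum f_jx^j\in H^2(X)\otimes\cL$, put
\[
\partial[f]=\sum_{k\ge0}\partial_{f_{-k},k}.
\]
These derivations act at fixed $x$. Write $\sigma=\log Q+D\log x+\tilde v$. Its derivatives lie in $H^2(X)\otimes\cL$, and $\partial[f]\sigma$ has the same non-positive part as $f$.

\smallskip\noindent\textbf{Step 1: the equations.}
Let $E$ be either $[\pt]_l$ with $l\ge1$, or an interior insertion $\gamma\in H^{2n-2}(X)$. Put $F_b=\br{[1]_b,E}$ for $b\ge1$. As $E$ varies, these series determine all $\vartheta_b$, and they determine $\tilde v$ by \eqref{eq-lift}. We have $V_E=e\cdot\pt$, where
\[
e=x^{-l}+\sum_kkF_kx^k\quad\text{or}\quad e=D\cdot\gamma+\sum_kkF_kx^k
\]
in the two cases.

Fix $H$ and $a\ge1$, and write $\partial=\partial_{H,0}$. Set $\partial F_0=\br{1,H,E}$, which is $0$ in the first case and $H\cdot\gamma$ in the second. Let
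\[
\phi=\sum_{r\ge1}\br{[1]_a,H,[\pt]_r}x^r,\qquad\text{so that}\qquad\phi'=\partial\vartheta_a .
\]
We claim that
\begin{equation}\label{eq-wdvv}
\partial[\vartheta_a\partial\sigma-\phi\sigma']\,F_b+[x^0](\phi\,\vartheta_b\,e)=\sum_{r\ge0}c^r_{ab}\,\partial F_r .
\end{equation}
This is the WDVV equation for $[1]_a,H,[1]_b,E$. The splitting that groups $[1]_a$ with $[1]_b$ gives the right side, by the proof of Lemma \ref{lem-ring}.

In the splitting that groups $[1]_a$ with $H$, the third insertion on that side has one of three types, by dimension. The first two are $[\delta]_{-r}$ with $\deg\delta=2n-4$, and an interior class of degree $2n-2$. By \eqref{eq-comb} and \eqref{eq-lift}, together they contribute $\partial[\vartheta_a\partial\sigma+\tilde v\phi']F_b$. The third type is $[\pt]_r$. By \eqref{eq-comb} with $\delta=1$, it contributes
\[
[x^0]\,\phi\Big(\vartheta_be+\int_Dv\,V_{[1]_b,E}\Big)=[x^0](\phi\vartheta_be)-\partial[(\phi\tilde v)']F_b .
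\]
Since $\phi D$ has only positive powers of $x$, the sum of these contributions is the left side of \eqref{eq-wdvv}.

\smallskip\noindent\textbf{Step 2: uniqueness.}
Consider two solutions of the system \eqref{eq-wdvv} that vanish at $Q=0$ and agree at $t=0$. Suppose they differ. Among the terms of their difference with lowest degree in $Q$, take those of lowest degree $j\ge1$ in $t$.

At $Q=0$, the derivation on the left of \eqref{eq-wdvv} is $\partial_{H,a}$. Subtract the two equations and look at the chosen degree in $Q$ and at degree $j-1$ in $t$. The only contribution is $\partial_{H,a}$ applied to the chosen terms. This vanishes for all $H$ and $a$, which is a contradiction.

\smallskip\noindent\textbf{Step 3: the candidate.}
At $Q=0$ we have $u=x^{-1}$, and the right side of \eqref{eq-closed} is $\sum s_kx^{-k}$. At $s=0$ we have $u=W|_{t=0}$. Indeed, $\omega-1$ and $\log(xW)$ involve only classes with $D\cdot\beta\ge2$, so \eqref{eq-disc} integrates the definition \eqref{eq-initial} of $\omega$. The right side of \eqref{eq-closed} is then $\tilde v|_{t=0}$. Induction on the degree in $Q$ now gives the existence and uniqueness of the $s_k$.

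For the rest of the proof we reuse our notation for the candidate solution:
\begin{itemize}
\item $\tilde v$ is the right side of \eqref{eq-closed}, and $R=\cO\langle u\rangle$;
\item $\vartheta_k$ is the element of $R$ with non-positive part $x^{-k}$;
\item $F_b$ is $\frac1l[x^l]\vartheta_b$ or $[x^0]((\gamma\cdot\tilde v)\vartheta_b)$, according to the type of $E$.
\end{itemize}
By Lemma \ref{lem-ring}, these agree with the invariants at $t=0$. It remains to verify \eqref{eq-wdvv} for them.

\smallskip\noindent\textbf{Step 4: tangent vectors to the candidate.}
We have
\[
\sigma=\log y(u)+\mu(y(u)),\qquad u/u'=-\omega(y(u))/\omega_0 .
\]
For $\eta\in H^2(X)\otimes R$, let $\nabla_\eta$ act on series in $y$ by $y^\beta\mapsto(\eta\cdot\beta)\,y(u)^\beta$. Let $\mathcal V$ be the $\cO$-module of pairs $(f,\xi)\in(H^2(X)\otimes\cL)\times\cL$ such that, for some $\eta\in H^2(X)\otimes R$,
\begin{equation}\label{eq-V}
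f+\xi\sigma'=\eta+\nabla_\eta\mu,\qquad \xi'-\nabla_\eta\log\omega\in R .
\end{equation}
It contains elements of two kinds.
\begin{itemize}
\item Let $\hat\partial$ be a derivation of the form $\partial[f]$, and put $\xi_{\hat\partial}=-\hat\partial u/u'$. Then $\hat\partial+\xi_{\hat\partial}\,x\partial_x$ is the same derivation taken at fixed $u$. Applying it to the two displayed equations above shows that $(\hat\partial\sigma,\xi_{\hat\partial})\in\mathcal V$. It also preserves $R$, so
\begin{equation}\label{eq-modR}
\hat\partial g+\xi_{\hat\partial}\,g'\in R\qquad\text{for all }g\in R .
\end{equation}
\item For $g\in R$ we have $(0,gu/u')\in\mathcal V$, with $\eta=g\,u\partial_u\log y(u)$.
\end{itemize}

Every element of $\mathcal V$ is the sum of one element of each kind. To see this, subtract such a sum so that $f$ and $\xi$ have only positive powers of $x$. For the terms of lowest order in $Q$ and $t$, \eqref{eq-V} says that $\xi'$ and $f+\xi D$ have no positive powers. Hence $f=\xi=0$.

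Now take $\partial=\partial_{H,0}$ and $\xi=\xi_\partial$. Let $\phi$ be the series without constant term such that $\phi'=\partial\vartheta_a$. The pair
\[
(\vartheta_a\partial\sigma-\phi\sigma',\ \vartheta_a\xi+\phi)
\]
lies in $\mathcal V$: multiply $\eta$ by $\vartheta_a$, and note that $\xi\vartheta_a'+\phi'\in R$ by \eqref{eq-modR}. Put $\hat\partial=\partial[\vartheta_a\partial\sigma-\phi\sigma']$. Decomposing the pair and using \eqref{eq-modR} again gives
\begin{equation}\label{eq-flow}
\hat\partial\sigma=\vartheta_a\partial\sigma-\phi\sigma',\qquad
\hat\partial\vartheta_b\equiv\vartheta_a\partial\vartheta_b-\phi\vartheta_b'\pmod R .
\end{equation}

\smallskip\noindent\textbf{Step 5: verification.}
Write $\psi=\phi\vartheta_b=\sum\psi_jx^j$. The second right side in \eqref{eq-flow} equals $\partial(\vartheta_a\vartheta_b)-\psi'$. Since $\hat\partial\vartheta_b$ has only positive powers of $x$,
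\[
\hat\partial\vartheta_b=\sum_rc^r_{ab}\,\partial\vartheta_r-\psi'-\sum_{k\ge1}k\,\psi_{-k}\,\vartheta_k .
\]
The coefficient of $x^l$, divided by $l$, is \eqref{eq-wdvv} for $E=[\pt]_l$.

For $E=\gamma$, substitute this formula and the first equation of \eqref{eq-flow} into
\[
\hat\partial F_b=\gamma\cdot[x^0]\big(\vartheta_b\,\hat\partial\sigma+\tilde v\,\hat\partial\vartheta_b\big).
\]
Since $[x^0](\psi\tilde v)'=0$, the result is
\[
\hat\partial F_b=\sum_{r\ge0}c^r_{ab}\,\partial F_r-(D\cdot\gamma)\,\psi_0-\sum_{k\ge1}k\,\psi_{-k}F_k ,
\]
which is again \eqref{eq-wdvv}. By Step 2, the candidate equals the series of relative invariants. \qed

\end{document}
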